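\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
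\newcommand{\fd}{\mathfrak d}
\newcommand{\DD}{\mathbb D}
\newcommand{\ta}{\tilde a}
\newcommand{\tp}{\tilde\phi}
\newcommand{\heff}{h_{\mathrm{eff}}}
\newcommand{\bonds}{\sum_{\langle xy\rangle}}

\begin{document}

\title{Derivation of the Landau--Lifshitz--Gilbert Equation\\ from Unitary Quantum Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider the nearest-neighbour quantum Heisenberg ferromagnet, in any dimension and for any fixed spin, with each spin coupled to an Ohmic reservoir of bosons. We let the lattice spacing tend to zero and the cutoff frequency of the reservoir tend to infinity at a polynomial rate. For well-prepared initial states, we prove that the one-site reduced density matrices converge, on average and in trace norm, to spin coherent states whose directions solve the Landau--Lifshitz--Gilbert equation. The damping constant equals the Ohmic coupling constant, which need not be small, and the energy absorbed by the reservoir converges to Gilbert's dissipation. The estimates are quantitative, do not depend on the volume, and hold as long as the classical solution is smooth. For an isotropic magnet relaxing towards an applied field they hold uniformly for all positive times.
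\end{abstract}

\section{Introduction}

The magnetization of a ferromagnet has two descriptions. On the atomic scale it is carried by quantum spins, whose evolution is linear and reversible. On the scale of domain walls it is a classical unit vector field that precesses and loses energy according to the equation of Landau and Lifshitz \cite{LL}, in the form given by Gilbert \cite{G}. The damping term in this equation was introduced on phenomenological grounds. It is usually attributed to a transfer of energy and angular momentum to an environment, and there are formal derivations along these lines. To our knowledge, no theorem obtains it from a Schr\"odinger equation. We prove such a theorem for a standard model of spins in contact with a reservoir, without taking the spin large or the coupling weak.

The rest of this section defines the microscopic model and the limiting equation. Section~\ref{sec:results} states the results and relates them to earlier work. Section~\ref{sec:proof} reduces them to four lemmas, which are proved in Sections~\ref{sec:classical} and~\ref{sec:manybody}.

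\subsection{The spin--reservoir Hamiltonian}

Fix a dimension $d\ge1$ and a spin $s\in\{\frac12,1,\frac32,\dots\}$. For integers $L\ge1$ and $\eps^{-1}\ge3$ let
\[
\T=\R^d/L\mathbb Z^d,\qquad \T_\eps=\eps\mathbb Z^d/L\mathbb Z^d,\qquad N=|\T_\eps|=(L/\eps)^d .
\]
The Hilbert space is $\bigotimes_{x\in\T_\eps}\mathbb C^{2s+1}\otimes\mathfrak F$, where $\mathfrak F$ is the bosonic Fock space over $L^2((0,\infty);\mathbb C^{3N})$. Each site carries a spin $S_x=(S_x^1,S_x^2,S_x^3)$, with $[S_x^1,S_x^2]=iS_x^3$ and cyclic permutations, and three annihilation operators $a_x(\omega)=(a^1_x(\omega),a^2_x(\omega),a^3_x(\omega))$ for each frequency $\omega>0$. The state evolves by
\begin{equation}\label{eq:schr}
i\partial_t\Psi_t=H\Psi_t,\qquad H=H_S+H_R,
\end{equation}
where
\begin{align}
H_S&=\bonds\Big[\eps^{-2}(s^2-S_x\cdot S_y)+\eps^{-1}S_x\cdot D_jS_y+S_x\cdot A_jS_y\Big]-\sum_xB(x)\cdot S_x,\\
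H_R&=H_f+\sum_x\phi_x\cdot S_x+\tfrac12\Gamma s^2N,\\
H_f&=\sum_x\int_0^\infty\omega\,a_x^*(\omega)\cdot a_x(\omega)\,d\omega,\qquad
\phi_x=\int_0^\infty g(\omega)\big(a_x(\omega)+a_x^*(\omega)\big)\,d\omega .
\end{align}
The symbol $\bonds$ denotes the sum over $x\in\T_\eps$ and $j\in\{1,\dots,d\}$, with $y=x+\eps e_j$. The real antisymmetric $3\times3$ matrices $D_j$ describe a Dzyaloshinskii--Moriya interaction, the real symmetric matrices $A_j$ an anisotropy, and $B\in C^\infty(\T;\R^3)$ an applied field. All of these may vanish. The number $\Gamma=2\int_0^\infty g^2\omega^{-1}d\omega$ only fixes the zero of energy. Hamiltonians of this form are used in \cite{ASH}.

\subsection{Scaling and assumptions on the coupling}

\begin{assumption}\label{ass}
Let $\alpha>0$ and $1\le\Lambda\le\eps^{-1}$. Let $F\in C_c^\infty((-1,1))$ be even and nonnegative with $F(0)=1$. The coupling function is
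\[
g(\omega)=\Big(\frac{\alpha}{\pi s}\,\omega\,F(\omega/\Lambda)\Big)^{1/2}.
\]
\end{assumption}

Since $g$ and $\omega^{-1/2}g$ are square integrable, $\phi_x$ is $H_f^{1/2}$-bounded. Hence $H$ is self-adjoint on the domain $D(H_f)$ and has form domain $D(H_f^{1/2})$. We shall use
\begin{equation}\label{eq:g}
g(\omega)^2\le C\omega,\qquad \Gamma\le C\Lambda,\qquad \|g\|_{L^2}^2\le\tfrac12\Gamma\Lambda .
\end{equation}

In microscopic units the Hamiltonian is $\eps^2H$. It has exchange constant one, Ohmic coupling $\alpha$ and cutoff frequency $\eps^2\Lambda$, and it is followed for times of order $\eps^{-2}$. We keep $s$ and $\alpha$ fixed. The small parameter of the problem is
\begin{equation}\label{eq:theta}
\theta=\frac1\Lambda+\begin{cases}\eps\Lambda^{3/2},&d=1,\\ \eps^2\Lambda^2\log(1/\eps),&d=2,\\ \eps^2\Lambda^2,&d\ge3.\end{cases}
\end{equation}
In all cases $\theta\ge\Lambda^{-1}+\eps^2\Lambda^2\ge\eps^{2/3}$.

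\subsection{The Landau--Lifshitz--Gilbert equation}

Let $A=\sum_jA_j$. For $m:\T\to\mathbb S^2$, the micromagnetic energy per volume and the effective field are
\begin{align*}
\cE[m]&=L^{-d}\int_\T\Big(\frac{s^2}2|\nabla m|^2+s^2\sum_jm\cdot D_j\partial_jm+s^2m\cdot Am-sB\cdot m\Big)dx,\\
\heff&=s\Delta m-2s\sum_jD_j\partial_jm-2sAm+B .
\end{align*}
The Landau--Lifshitz--Gilbert equation reads
\begin{equation}\label{eq:LLG}
\dot m=m\times\heff-\alpha\,m\times\dot m .
\end{equation}
Solving for $\dot m$ gives the parabolic form
\begin{equation}\label{eq:LLform}
(1+\alpha^2)\dot m=m\times\heff-\alpha\,m\times(m\times\heff).
\end{equation}
Taking the scalar product of \eqref{eq:LLG} with $\heff-\alpha\dot m$ shows that smooth solutions satisfy
\begin{equation}\label{eq:diss}
\cE[m_t]+\mathcal Q(t)=\cE[m_0],\qquad \mathcal Q(t)=\alpha s\int_0^tL^{-d}\int_\T|\dot m_\tau|^2\,dx\,d\tau .
\end{equation}

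\subsection{Notation}

No constant depends on $\eps$, $\Lambda$, $L$ or the quantum state. The norms $\|\cdot\|_{C^k}$ are supremum norms on $\T$. Functions on $\T$ are restricted to $\T_\eps$ without comment, and $\|u\|^2=\sum_x|u_x|^2$. From now on $\nabla$ is the lattice gradient, $(\nabla_ju)_x=\eps^{-1}(u_{x+\eps e_j}-u_x)$, and $\Delta_\eps=-\nabla^*\nabla$. Continuum derivatives are written $\partial$.

Let $O=(O_i)$ and $O'=(O'_i)$ be families of operators or numbers. We write $O\cdot O'=\sum_iO_iO_i'$, where the sum runs over all indices that are not displayed, and $\|O\Psi\|^2=\sum_i\|O_i\Psi\|^2$. Cross products are taken site by site. Real matrices $M$ act on the index, so that $\|MO\Psi\|\le\|M\|\,\|O\Psi\|$. The Hilbert--Schmidt norm is $\|M\|_\HS$, and $|M|$ is the operator norm of a $3\times3$ matrix. We write $\av O$ for the expectation in the normalized state under consideration.

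We define a symmetric matrix $J$ and a number $\lambda_0\ge0$ by
\begin{align}
(Ju)_x&=-(\Delta_\eps u)_x+\sum_j\Big[\eps^{-1}D_j(u_{x+\eps e_j}-u_{x-\eps e_j})+A_j(u_{x+\eps e_j}+u_{x-\eps e_j})\Big],\label{eq:J}\\
\lambda_0^2&=\max_j\big(|D_j|^2+|A_j|\big).\nonumber
\end{align}
Because $S_x\cdot S_x=s(s+1)$, we have $H_S=\frac12S\cdot JS-B\cdot S-sdN\eps^{-2}$.

\section{Main results}\label{sec:results}

For $u\in\mathbb S^2$, the spin coherent state $|u\rangle\in\mathbb C^{2s+1}$ is the normalized eigenvector of $u\cdot S$ with eigenvalue $s$. Let $\gamma_{x,t}$ be the reduced density matrix of $\Psi_t$ for the spin at $x$. We measure the quality of the initial state by
\begin{equation}\label{eq:eta}
\eta=\theta+\Big(\frac1N\sum_x\av{\Psi_0,(s-m_0(x)\cdot S_x)\Psi_0}\Big)^{1/2}+\Big|\frac1N\av{\Psi_0,H\Psi_0}-\cE[m_0]\Big| .
\end{equation}

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold and let $m$ be a smooth $\mathbb S^2$-valued solution of \eqref{eq:LLG} on $[0,t_*]\times\T$. Let $\Psi_0\in D(H_f^{1/2})$ be normalized with $\eta\le1$, and let $\Psi_t=e^{-itH}\Psi_0$. Then, for all $t\in[0,t_*]$,
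\begin{align}
\frac1N\sum_x\big\|\gamma_{x,t}-|m_t(x)\rangle\langle m_t(x)|\big\|_{\mathfrak S^1}^2&\le C\eta,\label{eq:main1}\\
\Big|\frac1N\av{\Psi_t,H_S\Psi_t}-\cE[m_t]\Big|+\Big|\frac1N\av{\Psi_t,H_R\Psi_t}-\mathcal Q(t)\Big|&\le C\sqrt\eta .\label{eq:main2}
\end{align}
Here $\|\cdot\|_{\mathfrak S^1}$ is the trace norm. The constant $C$ depends only on $d,s,\alpha,F,t_*$ and on upper bounds for $\lambda_0$, $\|B\|_{C^1}$ and $\sup_t(\|m_t\|_{C^6}+\|\dot m_t\|_{C^2}+\|\ddot m_t\|_{C^2})$.
\end{theorem}

\begin{remark}
Admissible initial states are obtained as follows. Take the product of the states $|m_0(x)\rangle$ and the coherent state of the reservoir with amplitude $-s\,m_0(x)\,\omega^{-1}g(\omega)\mathbf 1(\omega>\Lambda^{-1})$. The second term in \eqref{eq:eta} vanishes. By Lemma~\ref{lem:classical} below, $N^{-1}\av{H_S}=\cE[m_0]+O(\eps)$. Moreover $N^{-1}\av{H_R}=s^2\int_0^{1/\Lambda}g^2\omega^{-1}d\omega=O(\Lambda^{-1})$. Thus $\eta\le C\theta$.

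For $\Lambda=\eps^{-b}$ we have $\theta\to0$ whenever $0<b<1$ if $d\ge2$, and whenever $0<b<2/3$ if $d=1$. For $d\ge3$ the choice $b=2/3$ gives $\theta=2\eps^{2/3}$.
\end{remark}

\begin{remark}
The proof also gives a law of large numbers for the magnetization. Lemma~\ref{lem:onesite} and \eqref{eq:betabound} imply, for every bounded $u:\T\to\R^3$,
\[
\Big\|\frac1N\sum_xu(x)\cdot\big(S_x-sm_t(x)\big)\Psi_t\Big\|^2\le C\|u\|_\infty^2(\eta+N^{-1}).
\]
\end{remark}

\begin{remark}
The energy condition in \eqref{eq:eta} requires the reservoir to be initially close to its zero-temperature equilibrium with the magnetization. We do not treat thermal reservoirs, dipolar forces, or cutoffs between $\eps^{-1}$ and the exchange scale $\eps^{-2}$. We also make no statement past a singularity of $m$. Weak solutions of \eqref{eq:LLG} are in general not unique \cite{AS}.
\end{remark}

\subsection{Relaxation on the infinite time interval}

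The evolution \eqref{eq:schr} is reversible, so the reservoir could in principle return the energy it has absorbed. Our second result excludes this, on the macroscopic scale, for all positive times.

\begin{theorem}\label{thm:uniform}
Let Assumption~\ref{ass} hold, let $D_j=A_j=0$ for all $j$, and let $B\neq0$ be constant. Put $m_\infty=B/|B|$. Suppose that $m$ is a smooth $\mathbb S^2$-valued solution of \eqref{eq:LLG} on $[0,\infty)\times\T$ such that
\begin{equation}\label{eq:decay}
\|m_t-m_\infty\|_{C^6}\le\Upsilon e^{-t/\Upsilon}
\end{equation}
for some $\Upsilon>0$. Let $\Psi_0$ be as in Theorem~\ref{thm:main}. Then \eqref{eq:main1} and \eqref{eq:main2} hold for all $t\ge0$, with a constant depending only on $d,s,\alpha,F,|B|$ and $\Upsilon$. In particular,
\[
\limsup_{t\to\infty}\frac1N\Big(\av{\Psi_t,H_S\Psi_t}-\inf\operatorname{spec}H_S\Big)\le C\sqrt\eta .
\]
\end{theorem}

\begin{remark}
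Condition \eqref{eq:decay} does not require small data. Let $B=|B|e_3$ and $q\in2\pi L^{-1}\mathbb Z^d$. The spiral
\[
m_t(x)=\big(\sin\vartheta_t\cos(q\cdot x+\psi_t),\ \sin\vartheta_t\sin(q\cdot x+\psi_t),\ \cos\vartheta_t\big)
\]
solves \eqref{eq:LLform} if $(1+\alpha^2)\dot\psi=-(|B|+s|q|^2\cos\vartheta)$ and $\dot\vartheta=\alpha\dot\psi\sin\vartheta$. It satisfies \eqref{eq:decay} for every $q$ if $0\le\vartheta_0\le\pi/2$. For $q=0$ it does so whenever $0\le\vartheta_0<\pi$, which includes the reversal of an almost antiparallel magnetization.
\end{remark}

\subsection{Comparison with the literature}

The closest rigorous works concern the undamped equation. Moser, Prets and Spitzer \cite{MPS} derived a Landau--Lifshitz equation from a Heisenberg--Kac Hamiltonian in a mean-field limit. Fr\"ohlich, Knowles and Lenzmann \cite{FKL} proved Egorov theorems in the large-spin limit and in a mean-field continuum limit, where the exchange field is an integral operator. These works involve no reservoir, and their limiting equations conserve energy.

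Oscillator models of friction go back to \cite{FKM,CL}; see \cite{BD} for a rigorous treatment of a classical particle. They were applied to Gilbert damping, for classical spins or at a formal level, in \cite{GP,RP,RHM}. The work closest to ours is that of Anders, Sait and Horsley \cite{ASH}. They derive an operator equation with memory and noise from a Hamiltonian like \eqref{eq:schr}, and recover \eqref{eq:LLG} from it as a classical Ohmic approximation for large spins. Theorem~\ref{thm:main} justifies the limiting equation at fixed spin, including $s=1/2$, with an error bound. Other approaches put dissipation into the quantum evolution from the start, through a non-Hermitian Hamiltonian \cite{W}, a Lindblad equation \cite{NFC}, or a nonlinear equation for the density matrix \cite{AAEA}. Theorems on return to equilibrium such as \cite{JP,BFS} concern a small system weakly coupled to a field. Theorem~\ref{thm:uniform} gives only approximate relaxation, but for an extended system at fixed coupling.

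Our strategy comes from Leopold's derivation of the Maxwell--Schr\"odinger equations for fermions \cite{L}, which builds on \cite{P1,P2,LP}. There one counts the excitations of the particles and of the field relative to a product state. The growth of this count involves the kinetic energy of the excitations, which is in turn controlled by comparing the many-body energy with the classical one. Here the excitations are spin flips, and their kinetic energy is a rotated exchange energy. In \cite{L} the linear term in the energy comparison is controlled by the square root of a number operator. We subtract it instead, as in the relative energy method \cite{Daf}, which has been used for weak--strong uniqueness of \eqref{eq:LLG} in \cite{DS,DIP}. The averaging in Lemma~\ref{lem:bond} is an elementary analogue of the replacement lemmas of \cite{GPV,JM}.

The main new difficulty is that the coupling to the reservoir diverges in the limit that produces the damping. A direct Gr\"onwall estimate has a rate of order $\sqrt\Lambda$, and the resulting factor $e^{C\sqrt\Lambda t}$ overwhelms the error $\Lambda^{-1}$ made by neglecting the memory of the reservoir. Two devices remove this dependence. First, we measure the state of the reservoir relative to a spatial average of the spin \emph{operators}, so that the terms of order $\Lambda$ in the energy cancel. Second, we add the angular momentum of the fast reservoir modes to the functional. Its time derivative cancels the divergent torque exactly, and its size is bounded uniformly in $\Lambda$.

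\section{Proof of the main results}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $m$ be a smooth solution of \eqref{eq:LLG}, let $\sigma=sm$, and let $\lambda=\lambda_t$ be the Lipschitz constant of $m_t$. We often omit the time argument and write $m_x=m_t(x)$. The classical amplitude of the reservoir is
\[
f_t(\omega)=\zeta_t(\omega)-\frac{g(\omega)}\omega\sigma_t,\qquad
\zeta_t(\omega)=\frac{g(\omega)}\omega\int_0^te^{-i\omega(t-\tau)}\dot\sigma_\tau\,d\tau .
\]
With $K(t)=2\int_0^\infty g^2\omega^{-1}\cos(\omega t)\,d\omega$ and $(K*u)_t=\int_0^tK(t-\tau)u_\tau\,d\tau$, it satisfies
\begin{equation}\label{eq:f}
\dot f=-i\omega\zeta=-i\omega f-ig\sigma,\qquad \varphi:=2\operatorname{Re}\int gf\,d\omega=K*\dot\sigma-\Gamma\sigma .
\end{equation}
We define the total classical field and the residual by
\begin{equation}\label{eq:hr}
h=J\sigma-B+K*\dot\sigma,\qquad r=\dot\sigma-h\times\sigma .
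\end{equation}
Formula \eqref{eq:J} makes sense for all $x\in\T$, so $h$ and $r$ are functions on $\T$. The fluctuation operators are
\[
\delta_x=S_x-\sigma_x,\qquad n_x=s-m_x\cdot S_x=-m_x\cdot\delta_x,\qquad \ta=a-f,\qquad \tp=\phi-\varphi .
\]
The spectrum of $n_x$ is $\{0,1,\dots,2s\}$, and its kernel at site $x$ is spanned by $|m_x\rangle$. Moreover,
\begin{equation}\label{eq:casimir}
\delta_x\cdot\delta_x=s+2sn_x .
\end{equation}

\begin{definition}\label{def}
\begin{itemize}
\item The number of spin flips is $\cN=\sum_xn_x$.
\item For $x\ne y$ let $R_{xy}\in SO(3)$ be a rotation of smallest angle that takes $m_y$ to $m_x$, so that $|R_{xy}-1|=|m_x-m_y|$. The rotated exchange energy is
\[
\cD=\eps^{-2}\bonds\fd_{xy},\qquad \fd_{xy}=s^2-S_x\cdot R_{xy}S_y\ge0 .
\]
\item Let $\kappa^2=\kappa_0\Lambda$, where $\kappa_0\ge1$ depends only on $d,s,\alpha,F$ and is fixed in Section~\ref{sec:energy}. Put
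\[
\chi=\kappa^2(\kappa^2-\Delta_\eps)^{-1},\qquad \xi=\chi\delta,\qquad c(\omega)=\ta(\omega)+\frac{g(\omega)}\omega\,\xi .
\]
The energy of the reservoir excitations is $\cB=\int\omega\,c^*(\omega)\cdot c(\omega)\,d\omega\ge0$.
\item Finally, $\beta=N^{-1}\av{\cN+\cD+\cB}$.
\end{itemize}
\end{definition}

Next we expand the Hamiltonian around the classical state. Set
\begin{equation}\label{eq:K}
\cK_S=\tfrac12\delta\cdot J\delta-sdN\eps^{-2},\qquad
\cK_R=\int\omega\,\ta^*\cdot\ta\,d\omega+\tp\cdot\delta+s\Gamma\cN,\qquad \cK=\cK_S+\cK_R .
\end{equation}
Inserting $S=\sigma+\delta$ and $a=f+\ta$, and using $\sigma\cdot\delta=-s\cN$, gives
\begin{align}
H_S&=E_S+(J\sigma-B)\cdot\delta+\cK_S,\label{eq:HSexp}\\
H&=E_S+E_R+h\cdot\delta+\cI+\cK,\label{eq:Hexp}
\end{align}
where
\[
E_S=\tfrac12\sigma\cdot J\sigma-B\cdot\sigma,\qquad E_R=\int\omega\|\zeta\|^2d\omega,\qquad \cI=\int\omega\,(\bar\zeta\cdot\ta+\zeta\cdot\ta^*)\,d\omega .
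\]
The first lemma says that the excess energy $\cK$ controls $\cD$ and $\cB$.

\begin{lemma}\label{lem:energy}
There is a constant $C_0$, depending only on $d,s,\alpha,F$, such that for all normalized $\Psi\in D(H_f^{1/2})$, with $b=\lambda^2+\lambda_0^2$,
\begin{align}
\av\cK&\ge\tfrac12\av{\cD+\cB}-C_0b\av\cN-C_0(1+b)^2\theta N,\label{eq:coercive}\\
|\av{\cK_S}|&\le C_0(1+b)^2(\beta+\theta)N.\label{eq:KS}
\end{align}
\end{lemma}

For $\omega_0\ge1$, the angular momentum of the fast reservoir excitations at $x$ is
\[
\cL_x=-i\int_{\omega_0}^\infty\ta_x^*(\omega)\times\ta_x(\omega)\,d\omega .
\]

\begin{lemma}\label{lem:angular}
There is a constant $C_1$, depending only on $d,s,\alpha,F$, such that for all $u:\T_\eps\to\R^3$ and all normalized $\Psi\in D(H_f^{1/2})$,
\[
|\av{u\cdot\cL}|\le C_1\omega_0^{-1/2}\|u\|_\infty(\beta+\theta)N .
\]
\end{lemma}

The Gr\"onwall argument is applied to the following corrected energy.

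\begin{lemma}\label{lem:growth}
Let $\mu\ge0$, $v=h+\mu m$ and $\cM=\cK+\mu\cN-v\cdot\cL$. If $\Psi_0\in D(H_f)$ is normalized, then
\[
\Big|\frac d{dt}\frac{\av\cM}N\Big|\le C\big(\|v\|_{C^1}+\|\dot v\|_\infty\big)(\beta+\theta)+C\sqrt\Lambda\,\|r\|_{C^2}\sqrt\beta .
\]
The constant depends only on $d,s,\alpha,F$ and on upper bounds for $\lambda,\lambda_0,\mu,\omega_0$.
\end{lemma}

The last lemma collects the required facts about the classical solution.

\begin{lemma}\label{lem:classical}
Let $0<t_1\le\infty$ and $\mathsf m_t=\|\partial m_t\|_{C^5}+\|\dot m_t\|_{C^2}+\|\ddot m_t\|_{C^2}$. Suppose that $\sup_{t<t_1}\mathsf m_t+\int_0^{t_1}\mathsf m_t\,dt\le\Upsilon_1$. Then
\[
\sup_{t<t_1}\|h\|_{C^1}+\int_0^{t_1}\|\dot h\|_\infty dt\le C,\qquad
\int_0^{t_1}\|r\|_{C^2}dt\le\frac C\Lambda,\qquad
\Big|\frac{E_S}N-\cE[m_t]\Big|\le C\eps .
\]
If all $A_j$ vanish, then also $\int_0^{t_1}\|h+B\|_{C^1}dt\le C$. The constant depends only on $d,s,\alpha,F$ and on upper bounds for $\lambda_0,\|B\|_{C^1},\Upsilon_1$.
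\end{lemma}

These lemmas yield a stability estimate for
\[
\cG(t)=N^{-1}\av\cN+N^{-1}|\av\cK|+\theta .
\]

\begin{proposition}\label{prop}
Let $I$ be a time interval with left endpoint $t_0$. Let $\mu\ge0$ and $v=h+\mu m$. Suppose that, for some $c_*\in(0,\frac12]$ and $\Upsilon_2>0$,
\begin{gather*}
\mu-C_0(\lambda_t^2+\lambda_0^2)\ge c_*\quad\text{for all }t\in I,\\
\mu+\sup_I\|v\|_\infty+\int_I\big(\|v\|_{C^1}+\|\dot v\|_\infty\big)dt\le\Upsilon_2 .
\end{gather*}
Then, for every normalized $\Psi_0\in D(H_f^{1/2})$,
\[
\sup_I(\beta+\cG)\le C\Big(\cG(t_0)+\Lambda\Big(\int_I\|r\|_{C^2}dt\Big)^2\Big),
\]
where $C$ depends only on $d,s,\alpha,F,c_*,\Upsilon_2$.
\end{proposition}

\begin{proof}
The functions $\beta$ and $\cG$ are continuous in the state with respect to the form norm, and $e^{-itH}$ is bounded on the form domain. We may therefore assume that $\Psi_0\in D(H_f)$.

The hypotheses bound $\lambda_t$ and $\lambda_0$ in terms of $\Upsilon_2$. By \eqref{eq:coercive},
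\[
N^{-1}\av{\cK+\mu\cN}\ge c_*\beta-C\theta,\qquad \beta\le C\cG .
\]
Choose $\omega_0\ge1$ so large that $C_1\omega_0^{-1/2}\Upsilon_2\le c_*/2$. By Lemma~\ref{lem:angular}, there is a constant $C_2$ such that
\[
\Phi:=N^{-1}\av\cM+C_2\theta\ge\tfrac12c_*(\beta+\theta).
\]
We have $N^{-1}\av\cK=\Phi-C_2\theta-N^{-1}\av{\mu\cN-v\cdot\cL}$. Using Lemma~\ref{lem:angular} again, we obtain $\cG\le C\Phi$ and $\Phi\le C\cG$. Lemma~\ref{lem:growth} gives
\[
\frac d{dt}\sqrt\Phi\le C\big(\|v\|_{C^1}+\|\dot v\|_\infty\big)\sqrt\Phi+C\sqrt\Lambda\,\|r\|_{C^2},
\]
and the claim follows from Gr\"onwall's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the bound $|\av{u\cdot\delta}|\le C\|u\|\av\cN^{1/2}$ for real $u$, which is proved in Lemma~\ref{lem:onesite}. At $t=0$ we have $\zeta=0$, so $E_R=0$ and $\cI=0$. By \eqref{eq:Hexp} and Lemma~\ref{lem:classical},
\[
N^{-1}|\av\cK|\le\big|N^{-1}\av H-\cE[m_0]\big|+C\eps+C\big(N^{-1}\av\cN\big)^{1/2}.
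\]
Hence $\cG(0)\le C\eta$.

Take $I=[0,t_*]$, $c_*=\frac12$ and $\mu=\frac12+C_0(\sup_I\lambda_t^2+\lambda_0^2)$. Lemma~\ref{lem:classical} verifies the hypotheses of Proposition~\ref{prop} and shows that $\Lambda(\int_I\|r\|_{C^2}dt)^2\le C\Lambda^{-1}\le C\theta$. Therefore
\begin{equation}\label{eq:betabound}
\beta(t)+\cG(t)\le C\eta\qquad\text{for all }t\in I.
\end{equation}

A density matrix $\gamma$ and a rank-one projection $p$ satisfy $\|\gamma-p\|_{\mathfrak S^1}^2\le4(1-\tr\gamma p)$. This is an equality for pure $\gamma$, and it extends by convexity. Since $1-|m_x\rangle\langle m_x|\le n_x$, the left side of \eqref{eq:main1} is at most $4\beta$. This proves \eqref{eq:main1}.

By \eqref{eq:HSexp}, \eqref{eq:KS} and Lemma~\ref{lem:classical},
\[
\big|N^{-1}\av{H_S}-\cE[m_t]\big|\le C\big(\eps+\sqrt\beta+\beta+\theta\big)\le C\sqrt\eta .
\]
Finally, $\av H$ is conserved and $|N^{-1}\av H-\cE[m_0]|\le\eta$. The bound for $H_R=H-H_S$ now follows from \eqref{eq:diss}.
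\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniform}}

\begin{proof}
Here $m\times\heff=s\,m\times\Delta m+(m-m_\infty)\times B$. Equation \eqref{eq:LLform} and its time derivative give
\[
\|\dot m\|_{C^4}\le C\|m-m_\infty\|_{C^6},\qquad \|\ddot m\|_{C^2}\le C\|\dot m\|_{C^4}.
\]
By \eqref{eq:decay}, Lemma~\ref{lem:classical} applies with $t_1=\infty$.

Choose $t_0>0$ such that $C_0\lambda_t^2\le|B|/2$ for $t\ge t_0$. The preceding proof gives \eqref{eq:betabound} on $[0,t_0]$. On $I=[t_0,\infty)$ we take $\mu=|B|$ and $c_*=\frac12\min\{1,|B|\}$. Since $\lambda_0=0$, the first hypothesis of Proposition~\ref{prop} holds. With this choice of $\mu$,
\[
v=(h+B)+|B|(m-m_\infty).
\]
By Lemma~\ref{lem:classical} and \eqref{eq:decay}, $v$ is bounded and $\|v\|_{C^1}+\|\dot v\|_\infty$ is integrable over $I$, uniformly in $\eps$ and $\Lambda$. Proposition~\ref{prop} therefore extends \eqref{eq:betabound} to all $t\ge0$, and \eqref{eq:main1} and \eqref{eq:main2} follow as before. The last assertion holds because $\cE[m_t]\to-s|B|=N^{-1}\inf\operatorname{spec}H_S$.
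\end{proof}

\section{Properties of the Landau--Lifshitz--Gilbert solutions}\label{sec:classical}

\begin{proof}[Proof of Lemma~\ref{lem:classical}]
We have
\[
K(t)=\frac\alpha s\,\Lambda K_1(\Lambda t),\qquad K_1(t)=\frac2\pi\int_0^\infty F(\omega)\cos(\omega t)\,d\omega .
\]
The function $K_1$ is a Schwartz function, and $\int_0^\infty K_1\,dt=F(0)=1$. In particular $\|K\|_{L^1(0,\infty)}$ does not depend on $\Lambda$.

Formula \eqref{eq:J} gives $\|Ju\|_{C^k}\le C\|u\|_{C^{k+2}}$. If all $A_j$ vanish, it gives $\|Ju\|_{C^1}\le C\|\partial u\|_{C^2}$. Moreover,
\[
\dot h=J\dot\sigma+K(t)\dot\sigma_0+K*\ddot\sigma .
\]
The bounds on $h$, $\dot h$ and $h+B$ follow from Young's convolution inequality.

Equation \eqref{eq:LLG} can be written as $\dot\sigma=(\alpha\dot m-\heff)\times\sigma$. Thus
\[
r=\big[(B-J\sigma-\heff)+(\alpha\dot m-K*\dot\sigma)\big]\times\sigma .
\]
Taylor's theorem gives
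\begin{equation}\label{eq:taylor}
\|B-J\sigma-\heff\|_{C^2}\le C\eps^2\|\partial m\|_{C^5}.
\end{equation}
Let $K_2(t)=\int_t^\infty K_1(\tau)\,d\tau$. This function is integrable on $(0,\infty)$ and $K_2(0)=1$. An integration by parts yields
\[
\alpha\dot m_t-(K*\dot\sigma)_t=\alpha K_2(\Lambda t)\dot m_0+\alpha\int_0^tK_2(\Lambda\tau)\ddot m_{t-\tau}\,d\tau .
\]
The time integral of the $C^2$ norm of this expression is at most $C\Lambda^{-1}$. Since $\eps^2\le\Lambda^{-1}$, the bound on $r$ follows.

By \eqref{eq:taylor}, $N^{-1}E_S$ differs by $O(\eps^2)$ from the lattice average of $-\frac12\sigma\cdot(\heff+B)$. This function is bounded in $C^1$, and its mean over $\T$ is $\cE[m]$. The Riemann sum therefore has error $O(\eps)$.
\end{proof}

\section{Many-body estimates}\label{sec:manybody}

In Sections~\ref{sec:prelim}--\ref{sec:ang} the time is fixed, $\Psi\in D(H_f^{1/2})$ is normalized, and constants depend only on $d,s,\alpha,F$. The constants in Lemmas~\ref{lem:onesite}--\ref{lem:bond} depend only on $d$ and $s$.

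\subsection{Preliminary estimates}\label{sec:prelim}

We use two elementary observations. First, if $O$ is bounded and self-adjoint and $P$ is an orthogonal projection with $POP=0$, then
\begin{equation}\label{eq:split}
O=Z+Z^*,\qquad Z=\tfrac12(1+P)O(1-P),\qquad\|Z\Psi\|\le\|O\|\,\|(1-P)\Psi\| .
\end{equation}
Second, if $(Y_i)$ are symmetric operators and each $Y_i$ commutes with the bounded operator $Z_i$, then
\begin{equation}\label{eq:CS}
|\av{Y\cdot(Z+Z^*)}|\le2\|Y\Psi\|\,\|Z\Psi\| .
\end{equation}

\begin{lemma}\label{lem:onesite}
We can write $\delta_x=z_x+z_x^*$, where $z_x$ acts only on site $x$ and $\|z_x\Psi\|^2\le C\av{n_x}$. For real vectors $u$ and real matrices $M$ with $3N$ columns,
\begin{equation}\label{eq:lin}
|\av{u\cdot\delta}|\le C\|u\|\av\cN^{1/2},\qquad \|M\delta\Psi\|\le C\|M\|\av\cN^{1/2}+C\|M\|_\HS .
\end{equation}
If $M$ is a real $3N\times3N$ matrix whose diagonal blocks $M_{xx}$ vanish, then
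\begin{equation}\label{eq:quad}
|\av{\delta\cdot M\delta}|\le C\|M\|\av\cN+C\|M\|_\HS\av\cN^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{eq:split} to the components of $\delta_x$ with $P=|m_x\rangle\langle m_x|$, and use $1-P\le n_x$. This gives the decomposition and the first bound in \eqref{eq:lin}.

Operators on different sites commute and $z_x$ is bounded, so $\|[(Mz)_i,(Mz)_i^*]\|\le C\sum_kM_{ik}^2$. Hence
\[
\|Mz^*\Psi\|^2\le\|Mz\Psi\|^2+C\|M\|_\HS^2\le C\|M\|^2\av\cN+C\|M\|_\HS^2 ,
\]
which proves the second bound.

In \eqref{eq:quad} all factors that occur commute, so we may assume that $M$ is symmetric. Then
\[
\av{\delta\cdot M\delta}=2\av{z^*\cdot Mz}+2\operatorname{Re}\av{z\cdot Mz}.
\]
It remains to use $|\av{z\cdot Mz}|\le\|Mz^*\Psi\|\,\|z\Psi\|$.
\end{proof}

For $x\ne y$ we write $R=R_{xy}$ and
\[
\hat S_y=RS_y,\qquad \hat\delta_y=R\delta_y=\hat S_y-sm_x,\qquad k_{xy}=s(n_x+n_y)-\delta_x\cdot\delta_y .
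\]
Expanding $S_x\cdot\hat S_y$ gives $\fd_{xy}=s(n_x+n_y)-\delta_x\cdot\hat\delta_y$. Therefore
\begin{equation}\label{eq:kd}
k_{xy}=\fd_{xy}+\delta_x\cdot(W^R-U^R)\delta_y,\qquad W^R=\tfrac12(R-R^T),\quad U^R=\tfrac12(R-1)^T(R-1).
\end{equation}
Here $W^R$ is antisymmetric, $|W^R|\le|m_x-m_y|$ and $|U^R|\le|m_x-m_y|^2$.

\begin{lemma}\label{lem:twosite}
\begin{itemize}
\item[(a)] If $x\ne y$ and $W$ is real and antisymmetric, then
\[
|\av{\delta_x\cdot W\hat\delta_y}|\le C|W|\av{\fd_{xy}}^{1/2}\av{n_x+n_y}^{1/2}.
\]
\item[(b)] For $x\ne y$ there is a real matrix $U_{xy}$ with $|U_{xy}|\le2|m_x-m_y|^2$ such that
\[
\av{k_{xy}}\ge\av{\delta_x\cdot U_{xy}\delta_y}-C|m_x-m_y|^2\av{n_x+n_y}.
\]
\item[(c)] Let $M_x$ be real $3\times3$ matrices, and put $(M\delta)_x=M_x\delta_x$. Then $\nabla_j(M\delta)_x=Z_{x,j}+Z_{x,j}^*$, where $Z_{x,j}$ acts only on the spins at $x$ and $x+\eps e_j$, and
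\[
\|Z\Psi\|^2\le C\|M\|_\infty^2\av{\cD+\lambda^2\cN}+C\|\nabla M\|_\infty^2\av\cN .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The triple $\hat S_y$ is again a spin $s$. After a unitary change of basis at $y$, we may assume that it is given by the same matrices as $S_x$. The flip of the two tensor factors then exchanges $\delta_x$ and $\hat\delta_y$.

Let $P$ project onto the subspace where $S_x+\hat S_y$ has total spin $2s$. On the subspace of total spin $l$, the operator $\fd_{xy}$ equals $\frac12(2s(2s+1)-l(l+1))$. Thus $\fd_{xy}\ge1-P$. Vectors in the range of $P$ are symmetric, so $POP=0$ for every operator $O$ that changes sign under the flip.

(a) The operator $O=\delta_x\cdot W\hat\delta_y$ changes sign under the flip. Let $\Pi$ project onto $\ker(n_x+n_y)$. In the new basis this kernel is spanned by $|m_x\rangle\otimes|m_x\rangle$, so $\Pi\le P$. We also have $1-\Pi\le n_x+n_y$.

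There is a vector $\nu\in\mathbb C^3$ such that $\delta^a_x|m_x\rangle=\nu^a|1\rangle$ for $a=1,2,3$, where $|1\rangle$ is the eigenvector of $n_x$ with eigenvalue one. Hence
\[
O\,|m_x\rangle\otimes|m_x\rangle=\Big(\sum_{a,b}\nu^aW_{ab}\nu^b\Big)|1\rangle\otimes|1\rangle=0,
\]
that is, $O\Pi=0$. Since $POP=0$,
\[
\av O=\av{(1-P)\Psi,O\Psi}+\av{OP\Psi,(1-P)\Psi}.
\]
Both $\|O\Psi\|$ and $\|OP\Psi\|$ are at most $\|O\|\,\|(1-\Pi)\Psi\|$. This proves (a).

(b) In \eqref{eq:kd} write $W^R\delta_y=W^R\hat\delta_y+W^R(1-R)\delta_y$, and put $U_{xy}=W^R(1-R)-U^R$. By (a),
\[
|\av{\delta_x\cdot W^R\hat\delta_y}|\le\av{\fd_{xy}}+C|m_x-m_y|^2\av{n_x+n_y}.
\]

(c) With $y=x+\eps e_j$,
\[
\nabla_j(M\delta)_x=\eps^{-1}M_x(\hat\delta_y-\delta_x)+\eps^{-1}(M_y-M_xR)\delta_y .
\]
The first term changes sign under the flip, so we split it by \eqref{eq:split}. In the second term we insert $\delta_y=z_y+z_y^*$ and use $\eps^{-1}|M_y-M_xR|\le\|\nabla M\|_\infty+\lambda\|M\|_\infty$.
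\end{proof}

The next lemma covers all nearest-neighbour terms that will occur.

\begin{lemma}\label{lem:bond}
For each bond let $W_{xy}$ and $M_{xy}$ be real $3\times3$ matrices, with $W_{xy}$ antisymmetric. Suppose that $|W_{xy}|^2+|M_{xy}|+\lambda^2\le b$ for all bonds. Then
\[
\Big|\bonds\av{\delta_x\cdot(\eps^{-1}W_{xy}+M_{xy})\delta_y}\Big|\le\tfrac14\av\cD+Cb\av\cN+C(1+b)^2\theta N .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:twosite}(a) and the Cauchy--Schwarz inequality,
\[
\eps^{-1}\bonds|\av{\delta_x\cdot W_{xy}\hat\delta_y}|\le\tfrac18\av\cD+Cb\av\cN .
\]
What remains is $\bonds\av{\delta_x\cdot M'_{xy}\delta_y}$, where $M'_{xy}=M_{xy}+\eps^{-1}W_{xy}(1-R_{xy})$ satisfies $|M'_{xy}|\le2b$.

Let $\ell=\lfloor\eps^{-2/3}\rfloor$, so that $1\le\ell<\eps^{-1}$. For $y=x+\eps e_j$ we have
\[
\delta_y=\frac1\ell\sum_{k=1}^\ell\delta_{x+k\eps e_j}-\eps\sum_{k=1}^{\ell-1}\Big(1-\frac k\ell\Big)(\nabla_j\delta)_{x+k\eps e_j}.
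\]
None of the operators on the right acts on the site $x$.

The first sum produces a quadratic form with vanishing diagonal blocks. Its matrix has norm at most $Cb$ and Hilbert--Schmidt norm at most $Cb(N/\ell)^{1/2}$. By \eqref{eq:quad} it contributes at most $Cb\av\cN+CbN/\ell$.

In the second sum we use Lemma~\ref{lem:twosite}(c) with $M=1$. The operator $\delta_x$ is bounded and commutes with the $Z$'s that occur. By \eqref{eq:CS}, the contribution is at most
\[
Cb\,\eps\ell\sqrt N\,\|Z\Psi\|\le\tfrac18\av{\cD+\lambda^2\cN}+Cb^2\eps^2\ell^2N .
\]
Finally, $\ell^{-1}+\eps^2\ell^2\le3\eps^{2/3}\le3\theta$.
\end{proof}

We turn to the reservoir. Traces of $\chi$ are taken on scalar functions on $\T_\eps$. The eigenvalues of $-\Delta_\eps$ are $4\eps^{-2}\sum_j\sin^2(\pi\eps p_j)\ge16|p|^2$, where $p\in L^{-1}\mathbb Z^d$ and $|p_j|\le(2\eps)^{-1}$. Since $L\ge1$ and $\Lambda\ge1$, comparison with an integral gives
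\begin{equation}\label{eq:trace}
\Lambda\tr\chi\le\kappa_0\Lambda^2\tr(\Lambda-\Delta_\eps)^{-1}\le C\Lambda^2N\eps^d\int_{|p|\le\sqrt d/\eps}\frac{dp}{\Lambda+|p|^2}\le C\theta N .
\end{equation}
As $0\le\chi\le1$, it follows from \eqref{eq:lin} that
\begin{equation}\label{eq:xi}
\|\xi\Psi\|^2\le C\big(\av\cN+\theta N\big).
\end{equation}
For an interval $I\subset(0,\infty)$ put
\[
\tp^I=\int_Ig\,(\ta+\ta^*)\,d\omega,\qquad c^I=\int_Ig\,c\,d\omega,\qquad \Gamma_I=2\int_Ig^2\omega^{-1}d\omega .
\]

\begin{lemma}\label{lem:field}
We have $\tp^I=c^I+(c^I)^*-\Gamma_I\xi$ and $\|c^I\Psi\|^2\le\frac12\Gamma_I\av\cB$. For every real matrix $M$ with $3N$ columns,
\[
\|M\tp^I\Psi\|\le\sqrt{2\Gamma_I}\,\|M\|\av\cB^{1/2}+\|g\|_{L^2(I)}\|M\|_\HS+\Gamma_I\|M\xi\Psi\| .
\]
\end{lemma}

\begin{proof}
The identity follows from the definition of $c$, and the bound on $c^I$ from the Cauchy--Schwarz inequality in $\omega$. Each component $(Mc^I)_i$ is the sum of an annihilation operator, a number, and a self-adjoint spin operator. Hence $[(Mc^I)_i,(Mc^I)_i^*]=\|g\|_{L^2(I)}^2\sum_kM_{ik}^2$, and
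\[
\|M(c^I)^*\Psi\|^2=\|Mc^I\Psi\|^2+\|g\|_{L^2(I)}^2\|M\|_\HS^2 .
\]
The triangle inequality completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:energy}}\label{sec:energy}

\paragraph{The term $\cK_S$.}
By \eqref{eq:casimir}, $\frac12(\delta_x-\delta_y)\cdot(\delta_x-\delta_y)-s=k_{xy}$. With \eqref{eq:J} and \eqref{eq:kd} this gives
\[
\cK_S=\cD+\bonds\delta_x\cdot\Big[\eps^{-1}\big(\eps^{-1}W^R+D_j\big)+\big(A_j-\eps^{-2}U^R\big)\Big]\delta_y .
\]
Lemma~\ref{lem:bond} applies with $Cb$ in place of $b$ and yields
\begin{equation}\label{eq:KSD}
|\av{\cK_S-\cD}|\le\tfrac14\av\cD+Cb\av\cN+C(1+b)^2\theta N .
\end{equation}
This proves \eqref{eq:KS}.

\paragraph{The term $\cK_R$.}
Expanding the square in the definition of $\cB$ gives
\[
\cB=\int\omega\,\ta^*\cdot\ta\,d\omega+\tp\cdot\xi+\tfrac12\Gamma\,\xi\cdot\xi .
\]
Since $1-\chi=-\kappa^{-2}\Delta_\eps\chi$, we have $\xi\cdot\xi=\delta\cdot\chi\delta-\kappa^{-2}\nabla\xi\cdot\nabla\xi$. Therefore
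\begin{equation}\label{eq:KR}
\av{\cK_R}=\av\cB+\frac\Gamma{2\kappa^2}\|\nabla\xi\Psi\|^2+\av{\tp\cdot(\delta-\xi)}+\Gamma\av{s\cN-\tfrac12\delta\cdot\chi\delta}.
\end{equation}
We estimate the last two terms in turn.

First, $\tp\cdot(\delta-\xi)=\kappa^{-2}(\nabla\chi\tp)\cdot\nabla\delta$. Write $\nabla\delta=Z+Z^*$ as in Lemma~\ref{lem:twosite}(c). The field $\tp$ commutes with all spin operators, so \eqref{eq:CS} applies. The matrix $M=\nabla\chi$ satisfies $M^TM=\kappa^2\chi(1-\chi)$. Hence $\|M\|\le\kappa$ and $\|M\|_\HS^2\le3\kappa^2\tr\chi$. Also $\|M\xi\Psi\|\le\|\nabla\xi\Psi\|$, because $\chi$ commutes with $\nabla_j$. By Lemma~\ref{lem:field} and \eqref{eq:g},
\begin{align}
|\av{\tp\cdot(\delta-\xi)}|&\le\frac2{\kappa^2}\|Z\Psi\|\Big(\kappa\sqrt{2\Gamma\av\cB}+\kappa\sqrt{\tfrac32\Gamma\Lambda\tr\chi}+\Gamma\|\nabla\xi\Psi\|\Big)\nonumber\\
&\le\tfrac12\av\cB+\tfrac32\Lambda\tr\chi+\frac\Gamma{2\kappa^2}\|\nabla\xi\Psi\|^2+\frac{7\Gamma}{\kappa^2}\|Z\Psi\|^2.\label{eq:cross}
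\end{align}
The ratio $\Gamma/\Lambda$ depends only on $s,\alpha,F$, and the constant in Lemma~\ref{lem:twosite}(c) depends only on $d,s$. We can thus fix $\kappa_0\ge1$ so large that the last term is at most $\frac14\av{\cD+\lambda^2\cN}$.

For the last term in \eqref{eq:KR}, note that $\chi=\int_0^\infty\kappa^2e^{-\kappa^2\tau}e^{\tau\Delta_\eps}d\tau$. So $\chi(x,y)$ is a symmetric transition probability. The random walk generated by $\Delta_\eps$ has mean square displacement at most $2d\tau$ at time $\tau$, which gives
\begin{equation}\label{eq:moment}
\sum_y\chi(x,y)|m_x-m_y|^2\le2d\lambda^2\kappa^{-2}.
\end{equation}
Since $\chi$ is positive definite and translation invariant, $\chi(x,y)\le N^{-1}\tr\chi$.

By \eqref{eq:casimir} and the definition of $k_{xy}$,
\begin{equation}\label{eq:cancel}
s\cN-\tfrac12\delta\cdot\chi\delta=-\frac s2\tr\chi+\frac12\sum_{x\ne y}\chi(x,y)\,k_{xy}.
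\end{equation}
The multiple of $\cN$ has cancelled exactly. We apply Lemma~\ref{lem:twosite}(b) to each $k_{xy}$. Let $M$ now be the matrix with blocks $M_{xy}=\chi(x,y)U_{xy}$ for $x\neq y$ and $M_{xx}=0$. The Schur test, \eqref{eq:moment} and $|m_x-m_y|\le2$ give
\[
\|M\|\le C\lambda^2\kappa^{-2},\qquad \|M\|_\HS^2\le C\lambda^2\kappa^{-2}\tr\chi .
\]
By \eqref{eq:quad} and \eqref{eq:moment}, the expectation of \eqref{eq:cancel} is at least $-C\lambda^2\kappa^{-2}\av\cN-C\tr\chi$.

We insert this bound and \eqref{eq:cross} into \eqref{eq:KR}. Using $\Gamma\le C\Lambda\le C\kappa^2$ and \eqref{eq:trace}, we obtain
\[
\av{\cK_R}\ge\tfrac12\av\cB-\tfrac14\av\cD-C\lambda^2\av\cN-C\theta N .
\]
Together with \eqref{eq:KSD} this proves \eqref{eq:coercive}. \qed

\subsection{Proof of Lemma~\ref{lem:angular}}\label{sec:ang}

Inserting $\ta=c-\omega^{-1}g\,\xi$ into the definition of $\cL$ gives
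\[
|\av{u\cdot\cL}|\le C\|u\|_\infty\int_{\omega_0}^\infty\Big(\|c(\omega)\Psi\|^2+\frac g\omega\|c(\omega)\Psi\|\,\|\xi\Psi\|\Big)d\omega
+|\av{u\cdot(\xi\times\xi)}|\int_{\omega_0}^\infty\frac{g^2}{\omega^2}\,d\omega .
\]
By \eqref{eq:g}, $\int_{\omega_0}^\infty g^2\omega^{-3}d\omega\le C\omega_0^{-1}$. The first integral is therefore at most
\[
\omega_0^{-1}\av\cB+C\omega_0^{-1/2}\av\cB^{1/2}\|\xi\Psi\|,
\]
and we apply \eqref{eq:xi}.

The second integral diverges as $\Lambda\to\infty$, but its prefactor is only a commutator:
\[
\xi_x\times\xi_x=i\sum_y\chi(x,y)^2S_y .
\]
The second term is thus at most $s\|u\|_\infty\,\Gamma\omega_0^{-1}\tr\chi^2$. By \eqref{eq:g} and \eqref{eq:trace}, this is bounded by $C\omega_0^{-1}\|u\|_\infty\theta N$. \qed

\subsection{Estimating the growth of correlations}

We now prove Lemma~\ref{lem:growth}, with constants as stated there. Write $\DD O=i[H,O]+\partial_tO$.

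The operators $\cN$, $\cK$, $\cI$ and $\cL$ are $H_f$-bounded, with coefficients that are continuously differentiable in $t$. Indeed, $g$ has bounded support and $|f|+|\zeta|\le C_tg/\omega$. For $\Psi_0\in D(H_f)$, the map $t\mapsto\Psi_t$ is continuously differentiable in norm and continuous in the graph norm. Hence $\frac d{dt}\av O=\av{\DD O}$ for these operators, with the commutator understood as a quadratic form. The identities below are computed on finite-particle vectors of bounded frequency support, and they extend to $D(H_f)$ by continuity.

\subsubsection{The time derivative}

Write $J=2d\eps^{-2}+J^\circ$, where $J^\circ$ has vanishing diagonal blocks, and set
\[
Y=J^\circ\delta+\tp,\qquad X=J\delta+\tp+\Gamma\delta .
\]
The operator $Y_x$ commutes with $S_x$. The commutation relations give
\[
i[H,S_x]=(J^\circ S-B+\phi)_x\times S_x=\big(h-(2d\eps^{-2}+\Gamma)\sigma+Y\big)_x\times S_x
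\]
and $i[H,a]=-i\omega a-igS$. With \eqref{eq:f} and \eqref{eq:hr} we obtain
\begin{equation}\label{eq:heis}
\DD\delta=h\times\delta+X\times\sigma+Y\times\delta-r,\qquad \DD\ta=-i\omega\ta-ig\delta .
\end{equation}

We differentiate the terms in \eqref{eq:Hexp}, using $\dot\zeta=-i\omega\zeta+\omega^{-1}g\dot\sigma$, $\dot h=J\dot\sigma+\dot\varphi+\Gamma\dot\sigma$ and $h\times\sigma=\dot\sigma-r$. This gives
\begin{align*}
\dot E_S+\dot E_R&=h\cdot\dot\sigma=h\cdot r,\\
\DD(h\cdot\delta)&=\dot h\cdot\delta-X\cdot(\dot\sigma-r)+h\cdot(Y\times\delta)-h\cdot r\\
&=\dot\varphi\cdot\delta-\tp\cdot\dot\sigma+r\cdot X+h\cdot(Y\times\delta)-h\cdot r,\\
\DD\cI&=\tp\cdot\dot\sigma-\dot\varphi\cdot\delta .
\end{align*}
Since $\DD H=0$, we conclude that
\begin{equation}\label{eq:DK}
\DD\cK=-r\cdot X-h\cdot(Y\times\delta).
\end{equation}
Similarly, $\cN=-m\cdot\delta$ and $m_x\cdot r_x=0$ imply
\begin{equation}\label{eq:DN}
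\DD\cN=-s^{-1}r\cdot\delta-m\cdot(Y\times\delta).
\end{equation}

Split $\tp=\tp^<+\tp^>$, corresponding to the intervals $(0,\omega_0]$ and $(\omega_0,\infty)$. By \eqref{eq:heis},
\[
\DD(\ta^*\times\ta)=-ig\,(\ta+\ta^*)\times\delta,\qquad\text{hence}\qquad\DD\cL=-\tp^>\times\delta .
\]
The torque of the fast modes in \eqref{eq:DK} and \eqref{eq:DN} therefore drops out of $\DD\cM$, and
\begin{equation}\label{eq:DM}
\DD\cM=-v\cdot(J^\circ\delta\times\delta)-v\cdot(\tp^<\times\delta)-\dot v\cdot\cL-r\cdot(X+\mu s^{-1}\delta).
\end{equation}
The third term is bounded by Lemma~\ref{lem:angular}. We estimate the other three separately.

\subsubsection{The exchange term}

Let $V_x$ be the antisymmetric matrix with $V_xu=v_x\times u$. On a bond we have $J_{xy}=-\eps^{-2}+\eps^{-1}D_j+A_j=J_{yx}^T$. Hence
\[
v\cdot(J^\circ\delta\times\delta)=\bonds\delta_x\cdot(V_xJ_{xy}-J_{xy}V_y)\delta_y=\bonds\delta_x\cdot(\eps^{-1}W_{xy}+M_{xy})\delta_y,
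\]
where
\[
W_{xy}=(\nabla_jV)_x+[V_x,D_j],\qquad M_{xy}=-D_j(\nabla_jV)_x+V_xA_j-A_jV_y .
\]
The matrix $W_{xy}$ is antisymmetric, and $|W_{xy}|+|M_{xy}|\le C\|v\|_{C^1}$. The expression is linear in $v$, so we may apply Lemma~\ref{lem:bond} to $v/\|v\|_{C^1}$. We find
\begin{equation}\label{eq:t1}
|\av{v\cdot(J^\circ\delta\times\delta)}|\le C\|v\|_{C^1}(\beta+\theta)N .
\end{equation}

\subsubsection{The slow reservoir modes}

We have $v\cdot(\tp^<\times\delta)=-\tp^<\cdot V\delta$. With $G=(1-\Delta_\eps)^{-1}$,
\[
\tp^<\cdot V\delta=(G\tp^<)\cdot V\delta+(\nabla G\tp^<)\cdot\nabla(V\delta).
\]
We split $V\delta$ by Lemma~\ref{lem:onesite} and $\nabla(V\delta)$ by Lemma~\ref{lem:twosite}(c), and apply \eqref{eq:CS}. Since
\[
\|G\tp^<\Psi\|^2+\|\nabla G\tp^<\Psi\|^2=\|G^{1/2}\tp^<\Psi\|^2,
\]
this gives
\[
|\av{\tp^<\cdot V\delta}|\le C\|v\|_{C^1}\|G^{1/2}\tp^<\Psi\|\,\av{\cD+\cN}^{1/2}.
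\]
For $I=(0,\omega_0]$ we have $\Gamma_I+\|g\|_{L^2(I)}\le C\omega_0$, uniformly in $\Lambda$. Also $G\le\chi\le1$, because $\kappa\ge1$. Lemma~\ref{lem:field} with $M=G^{1/2}$, together with \eqref{eq:trace} and \eqref{eq:xi}, shows that $\|G^{1/2}\tp^<\Psi\|^2\le C(\beta+\theta)N$. Thus
\begin{equation}\label{eq:t2}
|\av{v\cdot(\tp^<\times\delta)}|\le C\|v\|_{C^1}(\beta+\theta)N .
\end{equation}

\subsubsection{The residual}

By Lemma~\ref{lem:field} with $I=(0,\infty)$, we have $\tp+\Gamma\delta=c^I+(c^I)^*+\Gamma(1-\chi)\delta$. Hence
\[
r\cdot(X+\mu s^{-1}\delta)=r\cdot\big(c^I+(c^I)^*\big)+\big(Jr-\Gamma\kappa^{-2}\chi\Delta_\eps r+\mu s^{-1}r\big)\cdot\delta .
\]
The expectation of the first term is at most $\sqrt{2\Gamma}\,\|r\|\av\cB^{1/2}$ in absolute value. The vector multiplying $\delta$ has norm at most $C\sqrt N\|r\|_{C^2}$, because $\Gamma\le C\kappa^2$. By \eqref{eq:lin} and \eqref{eq:g},
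\begin{equation}\label{eq:t3}
|\av{r\cdot(X+\mu s^{-1}\delta)}|\le C\sqrt\Lambda\,\|r\|_{C^2}\sqrt\beta\,N .
\end{equation}
Inserting \eqref{eq:t1}--\eqref{eq:t3} and Lemma~\ref{lem:angular} into \eqref{eq:DM} proves Lemma~\ref{lem:growth}. \qed

\end{document}
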